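\documentclass{elsart}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\DD}{\mathcal{D}}
\begin{document}

\begin{frontmatter}

\title{Convergence of a combinatorial Ricci flow to constant curvature in
dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A gradient flow for the edge lengths of a closed triangulated manifold of
dimension at least three is defined, using a discrete form of Perelman's
eigenvalue. Suppose that the normalized Ricci flow of a smooth metric converges
exponentially to constant curvature. Then on every sufficiently fine regular
triangulation the normalized combinatorial flow exists for all time, without
degeneration or retriangulation. It converges exponentially to a polyhedral
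metric whose cone angles are all exactly $2\pi$. This extends the theorem of
Chow and Luo to fine triangulations in higher dimensions. It applies, for
instance, to every closed three-manifold of positive Ricci curvature.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Chow and Luo \cite{CL} showed that the Ricci flow on a surface has a
counterpart on a fixed triangulation. Their flow is a gradient system of
ordinary differential equations. Under Thurston's combinatorial conditions it
converges exponentially to a constant curvature metric without cone points.
Glickenstein \cite{G1,G2} began the search for a three-dimensional version with
the combinatorial Yamabe flow of the sphere packings of Cooper and Rivin
\cite{CR}. Two difficulties appear there: simplices can degenerate, and the
curvature equation need not have a maximum principle. They are overcome in
\cite{G2} under a monotonicity hypothesis, and Ge, Jiang and Shen \cite{GJS}
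later continued the flow through degenerations. A conformal flow controls only
scalar curvature, however, and its limits generally have cone singularities
along the edges.

To reach a geometric structure one must let all edge lengths vary. For ideal
triangulations of manifolds with boundary or cusps this leads to Luo's flow
\cite{Luo}, which has a convex potential and a global theory \cite{FGH,FG}. On
a closed manifold Regge's action \cite{Regge} is indefinite. Several flows have
been proposed in this case \cite{MMAGY,GXZ,Sch,CM}; see \cite{Con} for an
instability of one of them and \cite{GGL} for finite element methods. To our
knowledge, their convergence as $t\rightarrow\infty$ is known only in examples
or near a stationary point.

In this paper we prove a theorem of Chow--Luo type for closed manifolds of every
dimension $n\geq3$. Our flow is the gradient flow of a discrete form of
Perelman's eigenvalue \cite{P1}. It uses only the complex and its polyhedral
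metric, and the same equation serves for spherical, Euclidean and hyperbolic
geometry. Start with any metric whose normalized Ricci flow converges
exponentially to constant curvature, and with any sufficiently fine regular
triangulation. Theorem \ref{main} says that no simplex ever degenerates, and
that the edge lengths converge exponentially to those of a geodesic
triangulation of a space form. The mesh is held fixed, and the limit has
\emph{exactly} constant curvature. In particular we obtain combinatorial
versions of Hamilton's theorem \cite{Ham} and of the differentiable sphere
theorem \cite{BS}. The smooth theorems are used in the proof.

The place of the maximum principle is taken by a maximum norm estimate, uniform
in time, for systems which are only approximately parabolic. It combines local
energy estimates with duality, in the manner of Schatz and Wahlbin \cite{SW}. We
apply it to the metric, after moving the vertices by a version of DeTurck's
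trick \cite{DeT}. We then apply it to the motion of the vertices, where an
approximate Bianchi identity shows that the total displacement over all time is
small.

\section{Combinatorial Ricci flow}

Let $\mathcal{S}$ be a finite simplicial complex whose realization
$|\mathcal{S}|$ is a closed connected manifold of dimension $n\geq3$. Its
$(n-2)$-simplices $H$ are called \emph{hinges}. We write $\phi_{i}$ for the
barycentric coordinates and $e_{ij}$ for the edge vectors. A \emph{Regge field}
$\sigma$ is a constant symmetric bilinear form on each $n$-simplex, these forms
agreeing on common faces. It is determined by the numbers
$\sigma(e_{ij},e_{ij})$, which are arbitrary.

A \emph{polyhedral metric} consists of a number $k$ and edge lengths
$\ell_{ij}$ for which every simplex is a nondegenerate geodesic simplex in the
model space of curvature $k$. We record the lengths in the Regge field $\gamma$
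with $\gamma(e_{ij},e_{ij})=\ell_{ij}^{2}$. For $k\neq0$ regard the model space
as a quadric, and parametrize each simplex by central projection from the affine
simplex with the same vertices. The metric tensor is then
\begin{equation}
\hat{\gamma}=\frac{c}{1-kq}-\frac{k\,dq\otimes dq}{4(1-kq)^{2}},\qquad
q=\sum_{i<j}\phi_{i}\phi_{j}\,c(e_{ij},e_{ij}), \label{hat}
\end{equation}
where $c$ is the Regge field of squared chords
$(4/k)\sin^{2}(\sqrt{k}\,\ell_{ij}/2)$. This is analytic in $k$ and equals
$\gamma$ when $k=0$.

The \emph{deficit} $\delta_{H}$ is $2\pi$ minus the sum of the dihedral angles
at $H$. We call a metric \emph{balanced} if $\sum_{H}\delta_{H}|H|=0$, where
$|H|$ is the volume of $H$, and if the derivative of this sum in $k$ is nonzero.
Thus $n(n-1)k$ is the mean scalar curvature. Balanced metrics form a manifold
with local coordinate $\gamma$. A Regge field $\tau$ is a tangent vector to it,
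and $\hat{\tau}$ denotes the resulting variation of $\hat{\gamma}$.

Let $\kappa$ be the logarithm of the number of $n$-simplices. For a piecewise
linear function $v$ put
\begin{align*}
F(\gamma,v) & =\int\left(4|\nabla v|^{2}+n(n-1)k\,v^{2}\right)
+\sum_{H}(2\delta_{H}-\kappa\delta_{H}^{2})\int_{H}v^{2},\\
N(\gamma,v) & =\int v^{2},\qquad\lambda(\gamma)=\min_{v\neq0}F/N,
\end{align*}
all integrals being taken with respect to $\hat{\gamma}$. Terms quadratic in
the deficits are familiar from lattice gravity \cite{HW}. We work on the open
set where the eigenvalue $\lambda$ is simple and has a positive eigenfunction
$v$, normalized by $N=1$. There we use the inner product
$(\sigma,\tau)_{\gamma,v}=\int\langle\hat{\sigma},\hat{\tau}\rangle
_{\hat{\gamma}}\,v^{2}\,dV_{\hat{\gamma}}$.

\begin{defn}
The \emph{combinatorial Ricci flow} is $\dot{\gamma}=2\,\mathrm{grad}\,\lambda$.
The \emph{normalized} flow is
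\begin{equation}
\dot{\gamma}=2\,\mathrm{grad}\,\lambda+\frac{2\lambda}{n}\gamma. \label{flow}
\end{equation}
\end{defn}

Along the first flow $\lambda$ is nondecreasing. The two flows differ by a
rescaling and a change of time.

\begin{prop}
\label{stationary}A balanced metric whose deficits all vanish is a stationary
point of (\ref{flow}), with $\lambda=n(n-1)k$ and $v$ constant.
\end{prop}

\begin{pf}
The statements on $\lambda$ and $v$ are clear. Differentiating $F/N$ at $v=1$
among balanced metrics gives $d\lambda=n(n-1)\,dk$. Schl\"{a}fli's formula,
together with the scale invariance of the dihedral angles $\beta_{H}$, gives in
each simplex
\begin{equation}
\sum_{H}|H|\,d\beta_{H}=(n-1)k\,d\Vol+\tfrac{1}{2}n(n-1)\Vol\,dk.
\label{schlafli}
\end{equation}
The left sides sum to zero, because the variation is balanced and the deficits
vanish. Hence $d\lambda=-(2\lambda/n)\,d\Vol/\Vol$. On the other hand
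$(\gamma,\cdot)_{\gamma,v}=2\,d\Vol/\Vol$. \qed
\end{pf}

For a smooth metric $g$ let $\lambda_{g}$ be the lowest eigenvalue of
$-4\triangle+\Sc$, and $u=e^{-f/2}$ its normalized eigenfunction. From now on
$\langle\cdot,\cdot\rangle$, when not under an integral, is the inner product of
$L^{2}(u^{2}dV_{g})$. Perelman's formula is
$d\lambda_{g}[\tau]=-\langle\Ric+\nabla^{2}f,\tau\rangle$, so the smooth
analogue of (\ref{flow}) is
\begin{equation}
\dot{g}=V(g)\doteqdot-2(\Ric+\nabla^{2}f)+\frac{2\lambda_{g}}{n}g.
\label{smooth}
\end{equation}
Write $\DD X$ for the Lie derivative of the metric along $X$. Diffeomorphism
invariance of $\lambda_{g}$ gives
\begin{equation}
\langle V(g),\DD X\rangle=\frac{2\lambda_{g}}{n}\langle g,\DD X\rangle.
\label{sbianchi}
\end{equation}

Solutions of (\ref{smooth}) come from the volume normalized Ricci flow by
pulling back along $-\nabla f$, rescaling, and changing time. The logarithmic
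rate of rescaling is proportional to $\lambda_{g}$ minus the mean scalar
curvature. If the volume normalized flow converges exponentially in $C^{\infty}$
to constant curvature, then this rate and $\nabla f$ decay exponentially. So the
solution of (\ref{smooth}) converges in the same way.

\begin{lem}
\label{stability}Let $g$ have constant curvature $k$, let $V^{\prime}$ be the
linearization of $V$ at $g$, and let $\Pi$ be the orthogonal projection onto the
space $\mathcal{P}$ of parallel symmetric tensors. There are $\alpha,c>0$ with
\[
\langle(-V^{\prime}+\alpha\DD\DD^{\ast})\sigma,\sigma\rangle\geq
c\,\langle\sigma-\Pi\sigma,\sigma-\Pi\sigma\rangle.
\]
\end{lem}

\begin{pf}
The operator $V^{\prime}$ vanishes on $\mathcal{P}$ and on the range of $\DD$.
Modulo that range, every $\sigma$ is the sum of a transverse traceless tensor
and a tensor $\varphi g$ \cite{Besse}.

On transverse traceless tensors $V^{\prime}=\triangle-2k$. This is strictly
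negative on the complement of $\mathcal{P}$; for $k<0$ use the Bochner
inequality $\int|\nabla\sigma|^{2}\geq n|k|\int|\sigma|^{2}$. If
$-\triangle\varphi=\mu\varphi$ with $\mu>0$, then
$V^{\prime}(\varphi g)=-(\mu-2(n-1)k)\varphi g$ modulo a multiple of
$\nabla^{2}\varphi$. When $k>0$, either $\mu\geq2(n+1)k$, or $\mu=nk$ and
$\varphi g$ is a Lie derivative. These eigenspaces project to orthogonal
subspaces of $\ker\DD^{\ast}$. So $-V^{\prime}$ is strictly positive, as a
quadratic form, on $\ker\DD^{\ast}\cap\mathcal{P}^{\perp}$.

Differentiating (\ref{sbianchi}) gives
$\langle V^{\prime}\sigma,\DD X\rangle=(8\lambda_{g}/n)\int uu^{\prime}\,
\mathrm{div}X$. The variation $u^{\prime}$ of $u$ is bounded in $L^{2}$ by
$\sigma$, so this cross term is bounded on $L^{2}$. Since $\DD\DD^{\ast}$ is
strictly positive on the range of $\DD$, a large $\alpha$ absorbs it. \qed
\end{pf}

\section{Fine triangulations}

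\begin{defn}
Give $|\mathcal{S}|$ the piecewise flat metric with all edges of length $h$. A
\emph{$\Lambda$-regular triangulation} of $(M,g_{0})$ of \emph{mesh} $h$ is a
homeomorphism $\Phi_{0}:|\mathcal{S}|\rightarrow M$ which is $C^{2}$ on closed
simplices and satisfies
$|d\Phi_{0}|,|d\Phi_{0}^{-1}|,|\nabla d\Phi_{0}|\leq\Lambda$. Its vertices are
$x_{i}^{0}=\Phi_{0}(i)$.
\end{defn}

The edgewise subdivisions of any smooth triangulation are examples, with
$\Lambda$ fixed and $h\rightarrow0$. In what follows $h$ is small, and $g$ ranges
over a $C^{\infty}$-compact set of metrics. Constants $C,c$ may depend on this set
and on $\Lambda$, but not on $h$. We write $A\lesssim B$ or $A=O(B)$ if
$|A|\leq C(\log1/h)^{C}B$. In particular $\kappa=O(1)$.

We call vertex positions $x=(x_{i})$ \emph{admissible} if, in a fixed finite
atlas, the displacements $x_{i}-x_{i}^{0}$ are at most $c_{0}$ and differ by at
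most $c_{0}h$ along edges. Here $c_{0}$ is small. In a chart we use the straight
simplices with vertices $x_{i}$. On $M$ we use the center of mass map
$\Phi:|\mathcal{S}|\rightarrow M$, whose value minimizes
$\sum\phi_{i}\,d_{g}(\cdot,x_{i})^{2}$ \cite{Kar,DGW}. Both are small Lipschitz
perturbations of $\Phi_{0}$, and hence are triangulations.

A \emph{discrete field} is a Regge field, a piecewise linear function, a family
$X=(X_{i}\in T_{x_{i}}M)$, or a tuple of these. We regard the first two as fields
on $M$ by means of $\Phi$, and $X$ as the vector field
$\partial_{x}\Phi[X]\circ\Phi^{-1}$. In a chart, a discrete field $z$ has one
matrix for each simplex or one value for each vertex. Let $|z|_{0}$ be the
function on $M$ giving their largest size within distance $Ch$. Let $|z|_{1}$ be
$|z|_{0}$ plus $h^{-1}$ times their oscillation there. For smooth $\psi$ put
\[
|\psi|_{j}=\sup_{B(\cdot,Ch)}\sum_{i\leq m}h^{\max(i-j,0)}|\nabla^{i}\psi|,
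\]
with $m$ large and fixed. The radius $Ch$ may grow from line to line; this
changes norms and averages of $|z|_{j}$ only by constant factors. Let
$\Vert z\Vert_{j}$ be the $L^{2}$ norm of $|z|_{j}$, and
$\Vert z\Vert_{1,\infty}=\sup|z|_{1}$. Note that $|z|_{1}\leq Ch^{-1}|z|_{0}$,
and that $|z|_{1}$ controls the variation of $z$ as a field on $M$. To multiply a
discrete field by a function we use the values of the function at vertices or at
midpoints of edges.

Let $b=b(g,x)$ be the Regge field with
$b(e_{ij},e_{ij})=d_{g}(x_{i},x_{j})^{2}$. Put $DX=\partial_{x}b[X]$, and
$Is=\partial_{g}b[s]$ for a smooth tensor $s$. Thus $Is$ is found by integrating
$s$ along the edges. For functions and vector fields $I$ is evaluation at the
vertices. Let $\delta_{H}^{0}$ be the deficit computed with $k=0$. Taylor
expansion in normal coordinates gives
\begin{equation}
\begin{gathered}
\Phi^{\ast}g=b+O(h^{2}),\qquad Iu=u+O(h^{2}),\qquad\delta_{H}^{0}(b)=O(h^{2}),\\
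I\psi=\psi+O(h|\psi|_{1}),\qquad DX=\DD X+O(h|X|_{1}).
\end{gathered}
\label{taylor}
\end{equation}
For functions and vector fields we also have
$\nabla I\psi=\nabla\psi+O(h|\psi|_{2})$. No logarithms are needed here.

We write $(\sigma,\tau)=\langle\sigma,\tau\rangle$ for Regge fields, and
$(X,Y)=\sum_{i}\langle\phi_{i},1\rangle\,g(X_{i},Y_{i})$. The Gram matrices are
banded and have bounded condition number, so by the Neumann series their
inverses decay exponentially. Consequently
\begin{equation}
|(z,y)|\leq\int w|y|_{0}\ \text{ for all }y\quad\Longrightarrow\quad
|z|_{0}(o)\lesssim h^{-n}\int e^{-c\,d(o,\cdot)/h}\,w. \label{gram}
\end{equation}

Suppose that $g$ and $x$ depend on time, with $\dot{g}$ bounded in $C^{\infty}$
and $\Vert\dot{x}\Vert_{1,\infty}\leq1$. Then $\dot{z}$ denotes the derivative of
the edge or vertex values, taken with a fixed connection in the case of vectors.
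Pulling back to $|\mathcal{S}|$ we find
\begin{equation}
\frac{d}{dt}\langle z,\psi\rangle=\langle\dot{z},\psi\rangle+\langle
z,\partial_{t}\psi+J\psi\rangle+O\Big(\int(h+|\dot{x}|_{1})|z|_{0}|\psi|_{1}
\Big), \label{transport}
\end{equation}
where the bundle map $J=O(|\dot{g}|+|\dot{u}|)$ represents the derivative of
$\langle\cdot,\cdot\rangle$.

The next lemma is known; see \cite{Chr}, and \cite{CMS,GN} for related results.
A prime denotes linearization, and $G$ is the Einstein tensor.

\begin{lem}
\label{flat}On a rectilinear triangulation in Euclidean space, the linearized
curvature tensor of a Regge field $\sigma$ is the measure
$\sum_{H}\delta_{H}^{\prime}(\sigma)\,\nu_{H}\otimes\nu_{H}\,dV_{H}$. Here
$\delta_{H}^{\prime}$ is the derivative of $\delta_{H}^{0}$ and $\nu_{H}$ is the
unit normal $2$-form. Let $\sigma$ have compact support, let $w$ and $s$ be
smooth, and let $W$ be a continuous piecewise smooth vector field. Then
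\begin{gather}
2\sum\delta_{H}^{\prime}(\sigma)\int_{H}w=\int\langle\nabla^{2}w-(\triangle
w)g,\sigma\rangle,\label{flat1}\\
\sum\delta_{H}^{\prime}(\sigma)\int_{H}\tr_{H}s=-\int\langle G^{\prime}
s,\sigma\rangle,\qquad\sum\delta_{H}^{\prime}(\sigma)\int_{H}\tr_{H}\DD W=0.
\label{flat2}
\end{gather}
Moreover $\sum\delta_{H}^{\prime}(\sigma)\int_{H}\tr_{H}\tau$ is symmetric in the
Regge fields $\sigma,\tau$.
\end{lem}

\begin{pf}
On each simplex $\sigma=\DD Z$ with $Z$ affine, and these fields can be matched
across a facet. So the linearized curvature vanishes off the hinges. Going once
around $H$, the field $Z$ changes by an infinitesimal rotation about $H$ of angle
$\delta_{H}^{\prime}$. Near an interior point of $H$, then, $\sigma$ differs by a
Lie derivative from the variation of a cone metric, and the formula holds. The
$(n-3)$-skeleton contributes nothing, since $\sigma$ is bounded and a cutoff at
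distance $\varepsilon$ from it has Hessian of $L^{1}$ norm at most
$C\varepsilon$.

Taking traces gives (\ref{flat1}) and the first identity in (\ref{flat2}). The
second follows for smooth $W$. By the divergence theorem it says that the
conormals of the hinges, weighted by $\delta_{H}^{\prime}$, sum to zero at each
$(n-3)$-simplex. So it holds for all $W$. By (\ref{schlafli}), the last sum is
the Hessian of $2\sum\delta_{H}^{0}|H|$. \qed
\end{pf}

\section{Variation of the functional}

Let $F^{0},N^{0}$ denote $F,N$ computed with the same edge lengths and $k=0$. Put
$L=F-\lambda_{g}N$ and $L^{0}=F^{0}-\lambda_{g}N^{0}$. Their smooth counterpart
is $\bar{L}=\int(4|\nabla u|^{2}+(\Sc-\lambda_{g})u^{2})$. In all three
$\lambda_{g}$ is held fixed when we differentiate. We study them at
\[
(\gamma,v)=\bb+z,\qquad\bb=(b,Iu),\qquad Z=\Vert z\Vert_{1,\infty}\leq h^{1/2}.
\]
With $\Theta=1+Z/h$ we have $\delta_{H}^{0}(\gamma)=O(h^{2}\Theta)$.

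\begin{lem}
\label{firstorder}In a chart, and up to terms which do not involve a given
smaller ball, $F^{0}=h^{n-2}\sum_{T}q_{T}$. Here $q_{T}$ depends only on the
values of $(\gamma,v)$ within distance $Ch$ of the simplex $T$, has derivatives
$O(1)$, and vanishes to second order where these values are constant. Hence, if
$|(\gamma,v)|_{1}\leq C$ and $\gamma$ is uniformly positive,
\[
d^{j}L^{0}[z_{1},\ldots,z_{j}]=O\Big(\int|z_{1}|_{1}\cdots|z_{j}|_{1}\Big),
\qquad j=1,2,3.
\]
For $j=3$ the integrand can be replaced by the sum of the three products in
which one factor is $|z_{i}|_{0}$.
\end{lem}

\begin{pf}
The Dirichlet integral and the $\kappa$ term already have this form. With all
indices lowered, the linearized curvature operator is the same at every constant
metric. Applied to $\gamma$ it gives a measure with mass $K_{H}(\gamma)$ on $H$,
where $K_{H}$ is linear and vanishes on constants. Let $a_{H}$ be the tensor
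$v^{2}\sqrt{\det\gamma}\,\gamma^{-1}\otimes\gamma^{-1}$, evaluated at one vertex
of $H$ in one adjacent simplex. By Lemma \ref{flat},
$2\delta_{H}^{0}\int_{H}v^{2}-K_{H}(\gamma)\cdot a_{H}$ vanishes to second order
on constants.

Interpolate the $a_{H}$ by a smooth partition of unity at scale $h$, obtaining a
field $\tilde{a}$. Replacing $a_{H}$ by the mean of $\tilde{a}$ over $H$ again
changes $K_{H}\cdot a_{H}$ by a term of the required form. What remains is the
pairing of $\tilde{a}$ with second derivatives of $\gamma$. One integration by
parts turns it into a sum, over facets, of jumps of $\gamma$ times integrals of
$\nabla\tilde{a}$. The estimates follow by splitting $z_{1}$ with a fixed
partition of unity. \qed
\end{pf}

\begin{lem}
\label{curved}For bounded $k$, the differences $F-F^{0}$ and $N-N^{0}$ are sums
of local terms $h^{n}aq$. Here $q$ is a function of $k$ and nearby values, with
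derivatives $O(1)$, and $a$ is $h^{2}$, a deficit $\delta_{H}^{0}$, or a
difference $v_{i}-v_{j}$ along an edge. If $C$ is large, exactly one
$k=k(\gamma)\in[-C,C]$ makes $\gamma$ balanced, and
$dk[\tau]=O(\Theta\int|\tau|_{0})$. With this $k$ and $j=1,2,3$,
\begin{equation}
d^{j}(F-F^{0})[z_{1},\ldots,z_{j}]=O\Big(h\prod_{i>1}\Vert z_{i}\Vert
_{1,\infty}\int|z_{1}|_{1}\Big), \label{correction}
\end{equation}
and the same holds for $N-N^{0}$. Furthermore
\begin{equation}
(\sigma,\tau)_{\gamma,v}=\int\langle\sigma,\tau\rangle_{\gamma}\,v^{2}
dV_{\gamma}+O\Big(h^{2}\Theta\sup|\sigma|_{0}\int|\tau|_{0}\Big).
\label{product}
\end{equation}
\end{lem}

\begin{pf}
By (\ref{hat}), each rescaled simplex depends smoothly on $kh^{2}$. Expanding in
this parameter, the only term not visibly of the stated form is
\[
k\Big(n(n-1)\int_{T}v^{2}-2\sum_{H\subset T}\frac{\partial\beta_{H}}{\partial
k}\Big|_{k=0}\int_{H}v^{2}\Big).
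\]
By (\ref{schlafli}) it vanishes when $v$ is constant on $T$, so it has that form
too. Derivatives of $h^{n}aq$ in $k$ and in directions $z_{i}$ are
$O(h^{n+1}\prod|z_{i}|_{1})$.

Taking $v=1$ and $\kappa=0$, we see that the balancing condition reads
$n(n-1)k\Vol(\gamma)=2\sum\delta_{H}^{0}|H|$, up to such terms. The right side is
bounded. Its derivatives are estimated in Lemma \ref{firstorder}, and the first
is $\sum\delta_{H}^{0}\int_{H}\tr_{H}\tau$. The implicit function theorem and the
chain rule give the claims on $k$ and (\ref{correction}). Finally
$\hat{\tau}=\tau+O(h^{2}|\tau|_{0}+h^{2}|dk[\tau]|)$, which gives
(\ref{product}). \qed
\end{pf}

In the next statement all derivatives in $d\bar{L}$ and $d^{2}\bar{L}$ are moved
off the discrete field by integration by parts.

\begin{prop}
\label{consistency}For every discrete $y=(\sigma,\varphi)$ and smooth $\psi$,
\begin{align*}
dL^{0}(\bb)[y] & =d\bar{L}(g,u)[y]+O\Big(h\int|y|_{1}\Big),\\
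d^{2}L^{0}(\bb)[I\psi,y] & =d^{2}\bar{L}(g,u)[\psi,y]+O\Big(h\int|y|_{1}
|\psi|_{2}\Big).
\end{align*}
\end{prop}

\begin{pf}
Replace $(g,u)$ by $(g,u)+\varepsilon\psi$. Write $\mathcal{O}(A)$ for a local
quantity which at $\varepsilon=0$ is $O(A)$ and has $\varepsilon$-derivative
$O(A|\psi|_{2})$, and likewise for sums of such quantities. It suffices to prove
the first formula with $\mathcal{O}$ in place of $O$, since the
$\varepsilon$-derivative of $\Phi$ contributes only
$O(h\int|y|_{0}|\psi|_{2})$.

Near a vertex $o$ make a quadratic change of coordinates, smooth in
$\varepsilon$, so that the metric is Euclidean to first order at $o$. Then
rescale by $h^{-1}$. The metric becomes the Euclidean one plus a tensor
$a=\mathcal{O}(h^{2})$, and the nearby vertices are $\mathcal{O}(1)$. With
$w=u^{2}$ we have $w-w(o)=\mathcal{O}(h)$. These bounds hold in $C^{m}$. It
follows that the first line of (\ref{taylor}) holds with $\mathcal{O}$, and that
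$\delta_{H}^{\prime}(\sigma)=\mathcal{O}(h|\sigma|_{1})$ at $b$. This disposes of
the Dirichlet integral, of $N^{0}$, and of the $\kappa$ term.

With $v=Iu$, the remaining variation is
\[
2\sum\delta_{H}^{\prime}(\sigma)\int_{H}v^{2}+\sum\delta_{H}^{0}\int_{H}
v^{2}\,\tr_{H}\sigma+4\sum\delta_{H}^{0}\int_{H}v\varphi.
\]
In the first sum replace $\int_{H}v^{2}$ by $\int_{\Phi(H)}w\,dV_{g}$. They
differ by $\mathcal{O}(h^{n})$, so the error is
$\mathcal{O}(h\int|\sigma|_{1})$. We can now argue edge by edge. Let $\sigma$
have size one and vanish on all edges but one, which ends at $o$. We must show
that
\begin{align*}
\Xi={} & 2\sum\delta_{H}^{\prime}(\sigma)\int_{\Phi(H)}w+w(o)\sum\delta_{H}
^{0}\int_{H}\tr_{H}\sigma\\
& -\int\langle\nabla^{2}w-(\triangle w)g-wG,\sigma\rangle\,dV_{g}
\end{align*}
is $\mathcal{O}(h^{n+1})$.

For $m$ large, $h^{2-n}\Xi$ is a $C^{3}$ function of the rescaled vertices and of
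$a,w\in C^{m}$, and it is linear in $w$. It vanishes when $a=0$, by
(\ref{flat1}). When $w=1$, Schl\"{a}fli's formula lets us subtract $|H|$ from the
volume of $\Phi(H)$ in the first sum. The derivative in $a$ at $a=0$ is then
\[
\sum\delta_{H}^{\prime}(\sigma)\int_{H}\tr_{H}(a+\DD W-Ia)+\sum\delta
_{H}^{\prime}(Ia)\int_{H}\tr_{H}\sigma+\int\langle G^{\prime}a,\sigma\rangle,
\]
where $W$ is the variation of $\Phi$. This is zero by Lemma \ref{flat}. Both
facts hold for all positions of the vertices. So Taylor's formula gives
$h^{2-n}\Xi=\mathcal{O}(h^{2}(h^{2}+h))$, as required.

The case $w=1$ shows that
$\sum\delta_{H}^{0}\int_{H}\tr_{H}\sigma=-\int\langle G,\sigma\rangle
+\mathcal{O}(h\int|\sigma|_{1})$ for all $\sigma$. Taking $\sigma=\varphi b$ and
dividing by $n-2$, we get
\begin{equation}
2\sum\delta_{H}^{0}\int_{H}\varphi=\int\Sc\,\varphi+\mathcal{O}\Big(h\int
|\varphi|_{1}\Big). \label{scalar}
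\end{equation}
Applied to the interpolant of $v\varphi$, this handles the third sum. \qed
\end{pf}

We now prove the approximate Bianchi identity.

\begin{prop}
\label{bianchi}Suppose that $\lambda(\gamma)$ is simple and bounded, and that $v$
is its normalized eigenfunction. Then
$d\lambda(\gamma)[DX]=O(h\Theta^{2}\int|X|_{1})$.
\end{prop}

\begin{pf}
We have $d\lambda[DX]=d(F-\lambda N)[(DX,\chi)]$ for any $\chi$, with $\lambda$
held fixed on the right. First consider $\tilde{L}=F^{0}-\lambda N^{0}$, and let
$X$ be a unit vector at one vertex $i$. In normal coordinates at $x_{i}$ we have
exactly $DX=X^{\flat}\otimes d\phi_{i}+d\phi_{i}\otimes X^{\flat}$. Near $i$
write $(\gamma,v)=\cc_{0}+y$ with $\cc_{0}=(\gamma_{0},v_{0})$. Here $\gamma_{0}$
is constant, $v_{0}$ is affine with differential $du(x_{i})$, and
$y=O(h^{2}\Theta)$. We may assume that $y$ is supported within distance $Ch$ of
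$x_{i}$.

Keeping $\gamma_{0}$ and $v_{0}$, move the vertex by
$s\gamma_{0}^{-1}X^{\flat}$. This gives a path $\cc_{s}$ with initial velocity
$(DX,\chi)$, which defines $\chi$. Since $\cc_{s}$ is flat and $v_{0}$ is affine,
$\tilde{L}(\cc_{s})$ is constant. By (\ref{flat1}), $d\tilde{L}(\cc_{s})[y]$ is
exactly the integral of $y$, on the moved simplices, against a fixed polynomial
with bounded coefficients. Its $s$-derivative is therefore
$O(h^{n}\cdot h^{-1}\cdot h^{2}\Theta)$. Expanding about $\cc_{0}$, we get
\[
d\tilde{L}(\cc_{0}+y)[(DX,\chi)]=0+O(h^{n+1}\Theta)+O\big(h^{n-2}\cdot
h^{-1}\cdot(h^{2}\Theta)^{2}\big).
\]
Summing over the vertices gives $O(h\Theta^{2}\int|X|_{0})$ for general $X$.

The same path shows that $\delta_{H}^{\prime}(DX)=O(h\Theta|X|_{0})$ at $\gamma$.
Also $\chi_{i}=du(X_{i})+O(h\Theta|X_{i}|)$, so
$\chi_{i}-\chi_{j}=O(h\Theta|X|_{1})$. Together with the bound on $dk$, this
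shows that the terms $h^{n}aq$ of Lemma \ref{curved} contribute
$O(h\Theta\int|X|_{1})$. \qed
\end{pf}

\section{A substitute for the maximum principle}

Let $g$ and $x$ depend on $t\in[0,t_{\ast}]$ as in (\ref{transport}). Consider a
discrete field $z=(z^{\prime},z^{\prime\prime})$ with $z^{\prime}(0)=0$. In this
section primes label components: $z^{\prime}$ is a Regge field or a vector field,
$z^{\prime\prime}$ is a function, and either may be absent.

A \emph{difference form} in a chart is a sum $B=h^{n-2}\sum_{T}B_{T}$, where
$B_{T}$ is bilinear, with coefficients $O(1)$, in the differences of values near
$T$. We call it \emph{coercive} if for each $y$ supported in a fixed coordinate
ball there is a $y^{\sharp}$, with the same first component, such that
\[
\Vert y^{\sharp}\Vert_{0}\lesssim\Vert y\Vert_{0},\qquad\Vert y^{\sharp}
\Vert_{1}\lesssim\Vert y\Vert_{1},\qquad B(y,y^{\sharp})\geq c\Vert
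y\Vert_{1}^{2}-C\Vert y\Vert_{0}^{2}.
\]

\begin{defn}
\label{approx}The field $z$ is \emph{approximately parabolic with source}
$\mu>0$ if $\Vert\dot{x}\Vert_{1,\infty}|z|_{0}\lesssim\mu$ and the following
hold.

(i) There is a bounded continuous family $A(t)$ of second order differential
operators plus smoothing operators such that, for all smooth $\psi$,
\[
(\dot{z}^{\prime},I\psi^{\prime})+\langle z,A\psi\rangle=O\Big(\int\mu
|\psi|_{1}+h|z|_{1}|\psi|_{2}\Big).
\]

(ii) The block $A_{22}$ is uniformly elliptic and invertible, and
$P=A_{11}-A_{12}A_{22}^{-1}A_{21}-J$ has uniformly positive principal symbol. The
solution operator $U(t,t_{0})$, $t\leq t_{0}$, of $\partial_{t}\psi=P\psi$
satisfies $\int_{0}^{t_{0}}\Vert U(t,t_{0})\Vert_{L^{2}\rightarrow L^{2}}
\,dt\lesssim1$.

(iii) For $h\leq R\leq h^{1/2}$, on each parabolic cylinder of radius $4R$ there
are coercive difference forms $B=B(t)$ such that, for $y$ supported there,
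\[
(\dot{z}^{\prime},y^{\prime})+B(z,y)=O\Big(\int(\mu+R|z|_{1}+|z|_{0}+\Vert
z\Vert_{0})|y|_{1}+|z|_{1}|y|_{0}\Big).
\]
\end{defn}

\begin{prop}
\label{maximum}In this situation
$\Vert z^{\prime}(t)\Vert_{1,\infty}\lesssim h^{-\varepsilon}\mu$ for every
$\varepsilon>0$, with a constant independent of $t_{\ast}$. If
$z=z^{\prime\prime}$ and nothing depends on time, the same bound holds for $z$.
\end{prop}

\begin{pf}
Fix a small $\eta>0$, and put $K=h^{-\eta}$, $\rho=hK^{n+3}$ and $R=K\rho$.
Extend functions by zero to negative times. Let $\Vert w\Vert_{\ast}$ be the
largest root mean square of $w$ over a cylinder
$B_{R}(o)\times(t_{0}-R^{2},t_{0}]$. Put
\[
a=\mu+\Vert\,|z|_{1}\Vert_{\ast},\qquad a_{1}=\mu+a/K.
\]
We shall show that $a\lesssim a_{1}$.

Let $\zeta$ be the spatial mollification of $z$ at scale $\rho$, formed in a fixed
atlas, and put $w=z^{\prime}-I\zeta^{\prime}$. Then
\begin{equation}
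\Vert z-\zeta\Vert_{\ast}+\Vert w\Vert_{\ast}\lesssim\rho a,\qquad\Vert
\dot{z}^{\prime}\Vert_{\ast}\lesssim a/h,\qquad\Vert\tfrac{d}{dt}I\zeta^{\prime
}\Vert_{\ast}\lesssim a/\rho. \label{crude}
\end{equation}
The first bound is Poincar\'{e}'s inequality, and the second follows from (iii)
and (\ref{gram}). For the third, test (iii) with the interpolant of the
mollifier, and use (\ref{transport}) and the second bound. On cylinders of radius
$\rho$ all these averages, and that of $|z|_{1}$, are bounded in the same way with
$\tilde{a}=K^{(n+2)/2}a$ in place of $a$. Note that
$(h/\rho+\rho)\tilde{a}\lesssim a/K$.

\emph{Low frequencies.} We claim that
\begin{equation}
\Vert\,|\zeta|+|\nabla\zeta|\,\Vert_{\ast}\lesssim a_{1}. \label{low}
\end{equation}
Each component of $\zeta$ or $\nabla\zeta$ at $(o,t_{0})$ is a sum of terms
$\langle z(t_{0}),\psi_{0}\rangle$. Here $\psi_{0}$ is obtained by an operator of
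order at most one from a mollifier centered at $o$. Put
$\chi=A_{22}^{-1}\psi_{0}^{\prime\prime}$ at time $t_{0}$, and
\[
\psi^{\prime}(t)=U(t,t_{0})(\psi_{0}^{\prime}-A_{12}\chi),\qquad\psi
^{\prime\prime}=-A_{22}^{-1}A_{21}\psi^{\prime}.
\]

For $\tau=t_{0}-t\leq1$, the operator $U$ is pseudodifferential. Up to uniformly
smoothing terms its symbol satisfies, for all $l$,
\[
|\partial_{x}^{\beta}\partial_{\xi}^{\beta^{\prime}}U|\leq C(1+|\xi
|)^{-|\beta^{\prime}|}(1+\tau|\xi|^{2})^{-l}.
\]
This is the standard parametrix \cite[Ch.~III]{Tre}. If its transport equations
are solved as ordinary differential equations in $t$, no time derivatives of $P$
are needed. With $d=d(o,\cdot)$, a dyadic decomposition in $\xi$ gives
\[
|\nabla^{j}\chi|\lesssim(d+\rho)^{1-n-j},\qquad|\nabla^{j}\psi|\lesssim
(d+\rho+\sqrt{\tau})^{-n-1-j}.
\]
For $\tau\geq1$, each $C^{j}$ norm of $\psi$ is bounded by a multiple of
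$\Vert U(t+\frac{1}{2},t_{0}-\frac{1}{2})\Vert$. By (ii), the space-time integrals
of $|\psi|_{1}$, $|\psi|_{2}$ and $|\partial_{t}\psi^{\prime}|_{1}$ are therefore
$O(1)$, $O(\rho^{-1})$ and $O(\rho^{-2})$. The same is true of their suprema over
cylinders of radius $\rho$.

Apply (i) to $(0,\chi)$ at time $t_{0}$. Then apply it to $\psi$, and integrate
(\ref{transport}). With
$\mathfrak{d}(y,\psi)=\langle y,\psi\rangle-(y,I\psi)$ we obtain
\[
\langle z(t_{0}),\psi_{0}\rangle=\int_{0}^{t_{0}}\mathfrak{d}(\dot{z}^{\prime
},\psi^{\prime})\,dt+O\Big(a_{1}+h\int|z(t_{0})|_{1}(d+\rho)^{-n-1}\Big).
\]
We have $\mathfrak{d}(y,\psi)=O(h\int|y|_{0}|\psi|_{1})$, and the time derivative
of the form $\mathfrak{d}$ is $O(\int|y|_{0}|\psi|_{1})$. Write
$z^{\prime}=I\zeta^{\prime}+w$. By (\ref{crude}) the first summand contributes
$O(h\tilde{a}/\rho)$. In the second we integrate by parts in time. This gives
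$O(h\tilde{a}/\rho+\rho\tilde{a})$ and a boundary term at $t_{0}$. Thus
\[
(|\zeta|+|\nabla\zeta|)(o,t_{0})\lesssim a_{1}+h\int\big(|z|_{1}+\rho^{-1}
|w|_{0}\big)(t_{0})\,(d+\rho)^{-n-1}.
\]
The last kernel has mass $O(h/\rho)$, so Minkowski's inequality gives
(\ref{low}).

\emph{High frequencies.} Fix a cylinder of radius $R$. Take a spatial cutoff
$\vartheta$ equal to one on $B_{3R/2}$ and supported in $B_{2R}$. Let $\cc(t)$ be
the constant field in the chart which minimizes the norm of
$y=\vartheta(z-\cc)$, using $(\cdot,\cdot)$ for the first component and $L^{2}$
for the second. Consider root mean squares over the cylinder of radius $3R$. By
(\ref{crude}), (\ref{low}) and Poincar\'{e}'s inequality, those of $|z|_{0}$,
$|\cc|$ and $R^{-1}|z-\cc|_{0}$ are $O(a_{1})$. That of $|y|_{1}$ is $O(a)$.

Test (iii) with $\vartheta y^{\sharp}$. Minimality gives
$(\vartheta\dot{\cc}^{\prime},y^{\prime})=0$, where $\dot{\cc}$ is the derivative
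in the chart. Hence
\[
(\dot{z}^{\prime},\vartheta y^{\prime})=\frac{1}{2}\frac{d}{dt}(y^{\prime
},y^{\prime})+O\Big(\int\big(hR^{-1}|\dot{z}^{\prime}|_{0}+R^{-1}|z-\cc|_{0}
+|\cc|\big)|y|_{0}\Big).
\]
Since $B$ sees only differences, $B(z,\vartheta y^{\sharp})-B(y,y^{\sharp})$ is
\[
O\Big(\int_{B_{3R}}R^{-1}|z-\cc|_{1}|y^{\sharp}|_{0}+R^{-1}|z-\cc|_{0}
|y^{\sharp}|_{1}+R^{-2}|z-\cc|_{0}|y^{\sharp}|_{0}\Big).
\]
These errors, and the right side of (iii), have average $O(aa_{1})$ over the
cylinder. Multiply by a cutoff in time at scale $R^{2}$, integrate, and use
coercivity. The mean of $|z|_{1}^{2}$ over the original cylinder is then
$O(aa_{1})$. Hence $a\lesssim a_{1}$. Since $K$ exceeds every power of
$\log1/h$, it follows that $a\lesssim\mu$.

On cylinders of radius $h$, the averages of $|z|_{1}$ and
$h|\dot{z}^{\prime}|_{0}$ are now $O((R/h)^{(n+2)/2}\mu)$. These averages bound
$|z^{\prime}|_{1}$ pointwise, and they bound $|z|_{1}$ in the time independent
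case. It remains to choose $\eta$ small. \qed
\end{pf}

\section{Long term existence and convergence}

Suppose that the solution $g_{t}$ of (\ref{smooth}) starting at $g_{0}$ converges
exponentially in $C^{\infty}$ to a metric $g_{\infty}$ of constant curvature. Take
$\alpha$, $\Pi$ and $\mathcal{P}$ from Lemma \ref{stability} for $g_{\infty}$, and
fix $0<\varepsilon<1/20$.

Choose $t_{1}$ comparable to $\log1/h$ so that $g_{t}-g_{\infty}$ is at most $h$
in $C^{m}$ for $t\geq t_{1}-1$. By a cutoff on $[t_{1}-1,t_{1}]$, change $g_{t}$
to a family $\bar{g}(t)$ which equals $g_{\infty}$ for $t\geq t_{1}$. Let
$\theta(t)$ rise smoothly from $0$ to $1$ on $[t_{1},t_{1}+1]$.

Let $\gamma(t)$ solve (\ref{flow}) with $\gamma(0)=b(g_{0},x^{0})$. We compare it
with the metric $g=\bar{g}+p$, where $p(t)\in\mathcal{P}$, by writing
\[
\gamma=b(g,x)+e,\qquad v=Iu+\varphi,\qquad z=(e,\varphi),\qquad Z=\Vert
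z\Vert_{1,\infty}.
\]
Define $D^{\ast}$ by $(D^{\ast}\sigma,X)=\langle\sigma,DX\rangle$, and let $x$ and
$p$ solve
\begin{equation}
\dot{x}=\alpha D^{\ast}e,\qquad\dot{p}=\theta\,\Pi e,\qquad x(0)=x^{0},\qquad
p(0)=0. \label{gauge}
\end{equation}
Integration by parts and (\ref{taylor}) give $|\dot{x}|_{0}\lesssim|e|_{1}$.

For $t\geq t_{1}$ the metric $g=g_{\infty}+p$ has constant curvature, and its
geodesic simplices with vertices $x$ triangulate $M$. So $b(g,x)$ has no
deficits, and Proposition \ref{stationary} applies to $\bb$. To record this, put
$r=h$ for $t<t_{1}$ and $r=0$ for $t\geq t_{1}$.

Let $\omega(t)$ equal $1$ on $[0,t_{1}+1]$ and satisfy
$0\leq\dot{\omega}/\omega\leq c_{1}$, with $\dot{\omega}/\omega=c_{1}$ for
$t\geq t_{1}+2$. Here $c_{1}>0$ is small and independent of $h$. Consider an
interval $[0,t_{\ast}]$ on which
\begin{equation}
\omega\Vert e\Vert_{1,\infty}\leq h^{3/4},\qquad\omega\Vert\dot{x}
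\Vert_{1,\infty}\leq h^{1/2}. \label{boot}
\end{equation}
Both quantities vanish at $t=0$. Since $\int_{0}^{\infty}\omega^{-1}dt=O(1)$,
these bounds keep $x$ admissible and $p$ small. We shall improve them.

\begin{lem}
\label{eigen}If $\Vert e\Vert_{1,\infty}\leq h^{3/4}$, then $\lambda(\gamma)$ is
simple and $v>0$. With $r_{1}=r+\Vert e\Vert_{1,\infty}$ we have
$\lambda(\gamma)-\lambda_{g}=O(r_{1})$ and $Z\lesssim h^{-\varepsilon}r_{1}$.
\end{lem}

\begin{pf}
Let $L_{\gamma}$, $L_{b}$ and $L_{g}$ be the symmetric bilinear forms belonging to
$L(\gamma,\cdot)$, $L(b,\cdot)$ and $\bar{L}(g,\cdot)$. Evaluate them on piecewise
linear functions $\chi_{1},\chi_{2}$. By Lemmas \ref{firstorder} and \ref{curved}
and by (\ref{scalar}), the differences $L_{\gamma}-L_{b}$ and $L_{b}-L_{g}$ are
$O(\Vert e\Vert_{1,\infty})$ and $O(h)$ times $\int|\chi_{1}|_{1}|\chi_{2}|_{1}$.
The same holds for $N$. By the minimax principle, the second eigenvalue of
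$L_{\gamma}$ has a positive lower bound.

Next, $L_{\gamma}(Iu,\chi)=O(r_{1}\int|\chi|_{1})$ and $N(\gamma,Iu)=1+O(r_{1})$.
So the lowest eigenvalue is simple and is $O(r_{1})$, and
$\Vert\varphi\Vert_{0}=O(r_{1})$ for the right sign of $v$. The eigenvalue
equation now gives
\[
L_{g}(\varphi,\chi)+\int u\varphi\int u\chi=O\Big((r_{1}+h^{3/4}\Vert
\varphi\Vert_{1,\infty})\int|\chi|_{1}\Big).
\]
The left side belongs to an invertible elliptic operator. The time independent
case of Proposition \ref{maximum} applies, with
$B=4\int\nabla\varphi\cdot\nabla\chi$. Absorbing the term with $\varphi$ gives the
bound on $Z$, and hence $v>0$. \qed
\end{pf}

In particular $\omega Z\leq h^{2/3}$.

We first look at the metric. For $y=(\tau,\chi)$ define
\[
E(\gamma,v)[y]=2\,dL[y]-2L\,dN[y]+\frac{4}{n}(\lambda_{g}+L)\,\partial_{\gamma
}N[\tau]+(N-1)\int u\chi\,dV_{g}.
\]
Along the flow $N=1$ and $L=\lambda(\gamma)-\lambda_{g}$. So (\ref{flow}) and the
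eigenvalue equation give
\begin{equation}
(\dot{\gamma},\tau)_{\gamma,v}=E(\bb+z)[y]=E(\bb)[y]+E^{\prime}(z,y)+O\Big(
Z^{2}\int|y|_{1}\Big). \label{weak}
\end{equation}
Here $E^{\prime}$ is the derivative of $E$ at $\bb$, and the remainder is bounded
by Lemmas \ref{firstorder} and \ref{curved}. We have
\[
E(\bb)[y]=\langle V(g),\tau\rangle+O\Big(r\int|y|_{1}\Big),
\]
by Proposition \ref{consistency} and (\ref{correction}) for $t<t_{1}$, and by
Proposition \ref{stationary} for $t\geq t_{1}$. In the first case we used that
$L(\bb)=\frac{1}{2}dL(\bb)[(0,Iu)]=O(h)$. From (\ref{gram}) and (\ref{product}) it
follows that $|\dot{\gamma}|_{0}\lesssim(r+Z)/h$.

To pass to the fixed inner product, form on each simplex the matrix
\[
\frac{(Iu)^{2}dV_{b}}{v^{2}dV_{\gamma}}\,\gamma b^{-1}\tau b^{-1}\gamma,
\]
with the scalar factor evaluated at the barycenter. Let $\tilde{\tau}$ be the Regge
field whose value on each edge is read from one adjacent simplex. The matrix minus
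$\tau$ has local oscillation $O(hZ|\tau|_{1})$. Hence
\begin{gather*}
(\dot{\gamma},\tilde{\tau})_{\gamma,v}=\langle\dot{\gamma},\tau\rangle
+O\Big((h+Z)(r+Z)\int|\tau|_{1}\Big),\\
|\tilde{\tau}-\tau|_{1}\lesssim Z|\tau|_{1},\qquad\tilde{\tau}=\tau
+\Gamma(z,\tau)+O\big((h+Z)Z|\tau|_{1}\big),
\end{gather*}
where $\Gamma$ is the bilinear bundle map obtained by linearizing the same formula
at $(g,u)$. Use $\tilde{\tau}$ in (\ref{weak}), and substitute
$\dot{\gamma}=I\dot{g}+D\dot{x}+\dot{e}$. Since
$\dot{g}=V(g)+\theta\Pi e+O(r)$, we get
\begin{equation}
\langle\dot{e}+D\dot{x}+\theta\Pi e,\tau\rangle-E^{\prime}(z,y)-\langle
V(g),\Gamma(z,\tau)\rangle=O\Big((r+hZ+Z^{2})\int|y|_{1}\Big). \label{error}
\end{equation}

\begin{lem}
\label{metric}The field $\omega z$, with $z^{\prime}=e$ and
$z^{\prime\prime}=\varphi$, is approximately parabolic with source $h$.
\end{lem}

\begin{pf}
By (\ref{boot}), the quantities $r+hZ+Z^{2}$ and
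$(h+Z)\Vert\dot{x}\Vert_{1,\infty}$ are $O(h/\omega)$. Let $\bar{E}$ be given by
the formula for $E$ with the smooth functionals. Up to $O(hZ\int|y|_{1})$, the form
$E^{\prime}(z,y)$ equals $2\,d^{2}L^{0}(\bb)[z,y]$ plus the remaining terms of
$\bar{E}^{\prime}(z,y)$. These are of order zero or of finite rank.

(i) Take $y=I\psi$ in (\ref{error}). Proposition \ref{consistency} replaces
$E^{\prime}$ by $\bar{E}^{\prime}$. For the term with $\dot{x}$ put
$W=\DD^{\ast}\psi^{\prime}$. Then
\[
\langle D\dot{x},I\psi^{\prime}\rangle\approx\langle\dot{x},W\rangle
\approx(\dot{x},IW)=\alpha\langle e,DIW\rangle\approx\alpha\langle e,\DD
W\rangle.
\]
The first error is $O(h\Vert\dot{x}\Vert_{1,\infty}\int|\psi|_{1})$. The other two
are $O(h\int|e|_{1}|\psi|_{2})$; in the last we integrate by parts and use
$IW-W=O(h|W|_{1})$. So (i) holds with $A$ defined by
\[
\langle z,A\psi\rangle=-\bar{E}^{\prime}(z,\psi)-\langle V(g),\Gamma
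(z,\psi^{\prime})\rangle+\langle(\alpha\DD\DD^{\ast}+\theta\Pi-\dot{\omega
}/\omega)e,\psi^{\prime}\rangle.
\]

(ii) The block $A_{22}$ belongs to the negative definite form
$-4L_{g}(\varphi,\chi)-2\int u\varphi\int u\chi$. For every smooth metric, taken
with its normalized eigenfunction, $\bar{E}[y]$ is the weighted inner product of
$V$ with $\tau$. Differentiating this identity shows that $P+J$ is the adjoint of
\[
-V^{\prime}+\alpha\DD\DD^{\ast}+\theta\Pi-\dot{\omega}/\omega.
\]
Its principal symbol is the positive form
$|\xi|^{2}|\sigma^{\perp}|^{2}+4\alpha|\sigma\xi|^{2}$, where $\sigma^{\perp}$ is
the restriction of $\sigma$ to $\xi^{\perp}$.

On $[0,t_{1}]$ this operator differs from that of Lemma \ref{stability} by at most
$Ce^{-ct}$, as a map from $H^{1}$ to $H^{-1}$. That lemma and G\aa rding's
inequality give $P\geq-Ce^{-ct}$ there, as a quadratic form. On $[t_{1},t_{1}+1]$
we have $P\geq-C$. Afterwards $P\geq c$, because $\theta=1$ while $c_{1}$, $p$ and
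$\dot{p}$ are small. The same bounds hold for $P+J/2$, which governs the norm of a
solution. Hence $\int\Vert U(t,t_{0})\Vert\,dt\leq C(1+t_{1})=O(1)$.

(iii) Choose a chart in which $g$ is Euclidean at the center of the cylinder, and
let $u_{0}$ be the value of $u$ there. Let $Q$ be the Hessian of $F^{0}$ at the
Euclidean metric and $v=u_{0}$. By the last statement of Lemma \ref{firstorder},
replacing $d^{2}L^{0}(\bb)$ by $Q$ makes an error of the kind allowed in (iii).
Also
\[
(D^{\ast}\sigma)_{i}=2\Big(\int\phi_{i}\Big)^{-1}\int\sigma\nabla\phi
_{i}+O(R|\sigma|_{1}+|\sigma|_{0}),
\]
with Euclidean integrals. So (\ref{error}) gives (iii) with
\begin{equation}
B(z,y)=-2Q(z,y)+4\alpha u_{0}^{2}\sum_{i}\Big(\int\phi_{i}\Big)^{-1}\int
e\nabla\phi_{i}\cdot\int\tau\nabla\phi_{i}. \label{frozen}
\end{equation}
This is a difference form by Lemma \ref{firstorder}. It is shown to be coercive in
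Appendix A. \qed
\end{pf}

Proposition \ref{maximum} and Lemma \ref{eigen} now give
\begin{equation}
\omega\Vert e\Vert_{1,\infty}\lesssim h^{1-\varepsilon},\qquad\omega Z\lesssim
h^{1-2\varepsilon}. \label{better1}
\end{equation}

We next look at the vertices.

\begin{lem}
\label{drift}We have
$\omega\Vert\dot{x}\Vert_{1,\infty}\lesssim h^{1-5\varepsilon}$.
\end{lem}

\begin{pf}
Put $Y=\dot{x}$. Differentiating $(Y,X)=\alpha\langle e,DX\rangle$ gives
\begin{equation}
(\dot{Y},X)+\alpha\langle DY,DX\rangle=\alpha\langle\dot{\gamma}-I\dot
{g},DX\rangle+O\Big(Z\int|X|_{1}\Big). \label{elastic}
\end{equation}
We claim that the right side is $O((r+Z+Z^{2}/h)\int|X|_{1})$. Within this error we
may replace $\langle\dot{\gamma},DX\rangle$ by $(\dot{\gamma},DX)_{\gamma,v}$.

For $t<t_{1}$ use (\ref{flow}). The gradient term is bounded by Proposition
\ref{bianchi}. By (\ref{sbianchi}), the normalizing term cancels
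$\langle I\dot{g},DX\rangle$ up to $O((h+Z)\int|X|_{1})$.

For $t\geq t_{1}$ we have $\dot{g}=O(Z)$. Proposition \ref{stationary} gives
\[
2\,dL(\bb)[y]=-\frac{4\lambda_{g}}{n}\,\partial_{\gamma}N(\bb)[\tau]
\]
for every $y$ and every position of the vertices. Differentiate in $x$ along $X$
and put $y=z$. This shows that $d^{2}L(\bb)[(DX,0),z]=O(Z\int|X|_{1})$, and hence
$E^{\prime}(z,(DX,0))=O(Z\int|X|_{1})$. Since $E(\bb)=0$ and
$|DX|_{1}\lesssim h^{-1}|X|_{1}$, the claim follows from (\ref{weak}).

As $|Y|_{0}\lesssim Z$, we may add a large multiple of $(Y,X)$ to the left side of
(\ref{elastic}). Then $\omega Y$ is approximately parabolic with source
$h^{1-4\varepsilon}$, by (\ref{boot}) and (\ref{better1}). Indeed (i) holds by
(\ref{taylor}), with $A=\alpha\DD^{\ast}\DD+C-\dot{\omega}/\omega$, and (ii) holds
if $C$ is large. In (iii) the form is a multiple of the Euclidean
$\int\langle\DD Y,\DD X\rangle$, which is coercive by Korn's inequality. Since
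$Y(0)=0$, Proposition \ref{maximum} applies. \qed
\end{pf}

For small $h$, the bounds in (\ref{better1}) and Lemma \ref{drift} are strictly
better than (\ref{boot}). They keep the solution of (\ref{flow}) and (\ref{gauge})
in a compact part of its domain. So the solution exists, and the bounds hold, for
all time.

Integrating, we find that $p$, $x-x^{0}$ and the difference quotients of $x-x^{0}$
along edges are $O(h^{1-5\varepsilon})$. After time $t_{1}$ they approach their
limits at the rate $h^{1-5\varepsilon}/\omega$, and $e$ tends to zero at least as
fast. Hence
\[
\gamma(t)\rightarrow b(g_{\infty}+p_{\infty},x_{\infty}).
\]
Since $t_{1}\leq C\log1/h$, we have $h^{1/2}/\omega(t)\leq Ce^{-ct}$ for all $t$.
So the rate of convergence does not depend on $h$. Renaming $\varepsilon$, we
arrive at the main result.

\begin{thm}
\label{main}Let $(M,g_{0})$ be a closed connected Riemannian manifold of dimension
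$n\geq3$. Suppose that its volume normalized Ricci flow converges exponentially in
$C^{\infty}$ to a metric of constant sectional curvature. Given $\Lambda$ and
$\varepsilon>0$, there are $h_{0},C,c>0$ such that the following hold on every
$\Lambda$-regular triangulation of mesh $h<h_{0}$.

\begin{enumerate}
\item The normalized combinatorial Ricci flow, starting from the balanced metric
of Lemma \ref{curved} with $\ell_{ij}(0)=d_{g_{0}}(x_{i}^{0},x_{j}^{0})$, exists
for all $t\geq0$.

\item The simplices stay uniformly nondegenerate. In fact, if $g_{t}$ is the
solution of (\ref{smooth}), then for all $t\geq0$
\[
\left\vert \frac{\ell_{ij}(t)}{d_{g_{t}}(x_{i}^{0},x_{j}^{0})}-1\right\vert
\leq Ch^{1-\varepsilon}.
\]

\item The lengths converge, and
$|\ell_{ij}(t)/\ell_{ij}(\infty)-1|\leq Ce^{-ct}$.

\item Every deficit of the limit is zero. The limit is a geodesic triangulation of
a smooth metric of constant sectional curvature on $M$.
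\end{enumerate}
\end{thm}

\begin{cor}
The conclusions of Theorem \ref{main} hold in each of the following cases:

\begin{enumerate}
\item $n=3$ and $g_{0}$ has positive Ricci curvature;

\item $g_{0}$ has positive curvature operator, or has positive and strictly
quarter pinched sectional curvature;

\item $g_{0}$ is sufficiently close in $C^{\infty}$ to a flat or hyperbolic metric;

\item $M$ is an orientable hyperbolic three-manifold and the Ricci flow of $g_{0}$
has no singularity in finite time.
\end{enumerate}
\end{cor}

\begin{pf}
The hypothesis of the theorem holds by \cite{Ham} in the first case, by
\cite{BW,BS} in the second, and by \cite{GIK,Ye} in the third. In the fourth, $M$
is atoroidal and is not a graph manifold. By Perelman's long time analysis
\cite{P2}, the rescaled flow comes arbitrarily close, up to diffeomorphism, to the
hyperbolic metric. From then on \cite{Ye} applies. \qed
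\end{pf}

\section{Further remarks}

Two features of $F$ deserve comment. The size of $\kappa$ is used only in Appendix
A, and any sufficiently large constant would serve. We chose a logarithm so that
the definition does not depend on $g_{0}$ or $\Lambda$. We do not know under what
conditions the $\kappa$ term can be dropped. The curved simplices are needed for the
passage to infinite time. They make every fine geodesic triangulation of a space
form an exact stationary point. Without this, the bound on the speed of the
vertices would be small but would not be integrable in time.

The theorem of Chow and Luo holds on coarse triangulations and does not depend on
the smooth theory. Ours requires a fine triangulation and a convergent smooth flow,
so it gives no new proof that a geometric structure exists. It would be very
interesting to continue the combinatorial flow through the singularities of the
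smooth one by local changes of the triangulation. We have not done this.

\section*{Appendix A}

In this appendix we prove that the form (\ref{frozen}) is coercive. Here no
constant depends on $\kappa$ or $h$, including those in $O(\cdot)$, and
$\Vert\cdot\Vert$ is the Euclidean $L^{2}$ norm. After rescaling we may assume that
$u_{0}=1$, that the triangulation covers the unit ball, and that
$y=(\sigma,\varphi)$ is supported in $B_{1/4}$. Write
$\delta_{H}^{\prime}=\delta_{H}^{\prime}(\sigma)$ and
\[
\varrho^{2}=\sum_{H}(\delta_{H}^{\prime})^{2}|H|,\qquad d^{2}=h^{-n}\sum
_{i}\Big|\int\sigma\nabla\phi_{i}\Big|^{2}.
\]

Let $s=\sigma\ast\eta$, where $\eta$ is an even mollifier at scale $h$. Decompose
$s=s^{\perp}+\DD Y$ on $\mathbb{R}^{n}$ by the Fourier transform, with
$\mathrm{div}\,s^{\perp}=0$. The Fourier transform of the linearized curvature of
$s$ has norm proportional to $|\xi|^{2}|\hat{s}^{\perp}|$. So Lemma \ref{flat}
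gives $\Vert\nabla^{j}s^{\perp}\Vert\leq Ch^{1-j}\varrho$ for $j\geq2$.

Take a cutoff $\vartheta$ equal to one on $B_{1/2}$ and supported in $B_{2/3}$. Put
$s_{1}=s-\DD(\vartheta Y)$, which is supported in $B_{2/3}$. Since $1-\vartheta$
vanishes near the support of $s$, every Sobolev norm of $s_{1}-s^{\perp}$ is
$O(\Vert\sigma\Vert)$. Put $A=\Vert\nabla s_{1}\Vert+\varrho+\Vert\sigma\Vert$ and
$w=\tr\,s_{1}$. Sobolev's inequality on balls of radius $Ch$ gives
\begin{equation}
\Vert Is_{1}-s_{1}\Vert\leq ChA,\qquad\Vert\nabla(Iw-w)\Vert\leq C(\varrho
+\Vert\sigma\Vert),\qquad\Vert Iw\Vert_{j}\leq C\Vert\sigma\Vert_{j}
\label{interp}
\end{equation}
for $j=0,1$.

\begin{prop}
\label{korn}We have $\Vert\sigma\Vert_{1}\leq C(A+d)$.
\end{prop}

\begin{pf}
On any ball of radius $Ch$ there is a piecewise linear vector field $Z$ with
$\sigma=\DD Z+O(\delta^{\prime})$, where $\delta^{\prime}$ is the largest nearby
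$|\delta_{H}^{\prime}|$. To see this, match affine potentials for $\sigma$ along a
spanning tree of the dual graph. The mismatch across any other facet is the sum of
a bounded number of the rotations found in the proof of Lemma \ref{flat}. So the
potentials agree at each vertex up to $O(h\delta^{\prime})$, and we take any one of
these values.

By Korn's inequality, two choices of $Z$ differ on their overlap by an
infinitesimal rigid motion and $O(h\delta^{\prime})$. Mollification preserves rigid
motions. So the vectors $W_{i}=(Z-Z\ast\eta)(x_{i})$ are well defined up to
$O(h\delta^{\prime})$, and we take them to be zero away from the support of
$\sigma$. Since $I\DD=\DD I$, we obtain $\sigma-Is=\DD W+O(\delta^{\prime})$. With
$X=W+I(\vartheta Y)$, it follows from (\ref{interp}) that
\[
\sigma=s_{1}+\DD X+\sigma_{1},\qquad\Vert\sigma_{1}\Vert\leq ChA.
\]
All these fields are supported in $B_{3/4}$.

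Let $\Omega=B_{7/8}$. On piecewise linear vector fields $\tilde{X}$, the functional
$\int\langle\sigma-s_{1},\DD\tilde{X}\rangle$ is bounded by
$C(d+\Vert\sigma\Vert)\Vert\tilde{X}\Vert_{L^{2}(\Omega)}$ and vanishes on rigid
motions. Represent it by an $L^{2}$ field, and solve the traction problem of linear
elasticity on $\Omega$ with this load. The solution $U$ has $H^{2}$ norm at most
$C(d+\Vert\sigma\Vert)$, and
\[
\int_{\Omega}\langle\DD(X-U),\DD\tilde{X}\rangle=-\int_{\Omega}\langle
\sigma_{1},\DD\tilde{X}\rangle.
\]
Take $\tilde{X}=X-U_{h}$, where $U_{h}$ is a piecewise linear approximation of $U$
with $H^{1}$ error at most $Ch\Vert U\Vert_{H^{2}}$. This gives
$\Vert\DD(X-U)\Vert_{L^{2}(\Omega)}\leq Ch(A+d)$.

So $\sigma$ is within $Ch(A+d)$, in $L^{2}(\Omega)$, of the field $s_{1}+\DD U$,
whose $H^{1}$ norm is at most $C(A+d)$. Poincar\'{e}'s inequality on balls of
radius $Ch$ completes the proof. \qed
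\end{pf}

\begin{cor}
If $\kappa$ is large, the form (\ref{frozen}) is coercive.
\end{cor}

\begin{pf}
Put $\chi=n(\varphi+Iw/4)$ and $y^{\sharp}=(\sigma,-\chi)$. The bounds on
$y^{\sharp}$ follow from (\ref{interp}). By Schl\"{a}fli's formula,
\[
-Q(y,y^{\sharp})=-\sum\delta_{H}^{\prime}\int_{H}\tr_{H}\sigma+4\sum\delta
_{H}^{\prime}\int_{H}(\chi-\varphi)+8\int\nabla\varphi\cdot\nabla\chi
+2\kappa\varrho^{2}.
\]
In the integrals over $H$, replace $\sigma$ by $\sigma\ast\eta\ast\eta$ and
$\chi-\varphi$ by $(\chi-\varphi)\ast\eta$. The error is
$O(\varrho\Vert y\Vert_{1})$. Now use (\ref{flat1}) and (\ref{flat2}), together with
the identities
\[
\Sc^{\prime}s=-\triangle\,\tr\,s^{\perp},\qquad\int\langle G^{\prime}
s,s\rangle=\tfrac{1}{2}\Vert\nabla s^{\perp}\Vert^{2}-\tfrac{1}{2}\Vert
\nabla\tr\,s^{\perp}\Vert^{2}.
\]
Put $\tilde{\varphi}=\varphi+w/4$. Up to
$O((\varrho+\Vert\sigma\Vert)\Vert y\Vert_{1})$, we find that $-Q(y,y^{\sharp})$
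equals
\[
\tfrac{1}{2}\Vert\nabla s_{1}\Vert^{2}-2\int\nabla w\cdot\nabla\tilde{\varphi
}+8n\Vert\nabla\tilde{\varphi}\Vert^{2}+2\kappa\varrho^{2}.
\]
Since $|\nabla w|^{2}\leq n|\nabla s_{1}|^{2}$, this is at least
$\frac{1}{4}\Vert\nabla s_{1}\Vert^{2}+4n\Vert\nabla\tilde{\varphi}\Vert
^{2}+2\kappa\varrho^{2}$. The second term of (\ref{frozen}) is at least $cd^{2}$.
By Proposition \ref{korn} and Young's inequality,
\[
B(y,y^{\sharp})\geq c\Vert y\Vert_{1}^{2}+(4\kappa-C)\varrho^{2}-C\Vert
y\Vert_{0}^{2}.
\]
The middle term is nonnegative for large $\kappa$. \qed
\end{pf}

\end{document}
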